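# How large a projective subspace does an $L$-convex-concave set contain?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khovanskii and Novikov conjectured that an $L$-convex-concave subset of $\mathbb RP^n$ contains a projective subspace of dimension $n-1-l$, where $l=\dim L$. We prove that every such set contains a subspace of dimension at least of order $n^{\min(1,\,1/2+1/l)}$ when $l$ is fixed. For $l\ge4$ we construct sets with smooth nondegenerate boundary in which all subspaces have dimension $O\big((n\log n)^{1/2+3/(l-3)}\big)$. Thus the conjectured dimension is correct up to a constant factor for $l\le2$, and the best exponent valid for all $l$ is exactly $1/2$.

## Introduction

### Convex-concave sets and the Main Hypothesis

Let $L\subset\mathbb RP^n$ be a projective subspace of dimension $l\ge1$, and put $k=n-l$. A subset of a projective space is *convex* if it is a nonempty convex subset of some affine chart. Following [KN1], a closed set $A$ disjoint from $L$ is *$L$-convex-concave* if:

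1. its sections by the $(l+1)$-dimensional subspaces through $L$ are convex;
2. its projections from the hyperplanes of $L$ have open convex complements.

The Main Hypothesis of [KN1] asks for a projective subspace of dimension $k-1$ inside $A$. For sets with smooth nondegenerate boundary it is a special case of a conjecture of Arnold [Ar].

Khovanskii and Novikov showed in [KN1] that the hypothesis is invariant under $L$-duality. They deduced it for $l=1$ when all sections are octagons with sides in four fixed directions. In [KN2] they proved it for $n=3$, and in [KN3] they disproved an affine analogue. We know of no earlier estimate, valid for arbitrary sections, that gives a subspace whose dimension grows with $n$.

### The results

Let $R(k,l)$ be the largest integer $r$ such that every $L$-convex-concave subset of $\mathbb RP^{k+l}$ with $\dim L=l$ contains a projective subspace of dimension $r-1$. Clearly $1\le R(k,l)\le k$, and the Main Hypothesis says that $R(k,l)=k$.

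**Theorem 1.** *For every $l\ge1$ there is $c_l>0$ such that, for all $k$,*
$$R(k,l)\ge c_l\,k^{\min(1,\ \frac12+\frac1l)}.$$

In particular, for $l=1$ the assumption of octagonal sections can be dropped at the cost of a constant factor in the dimension. For large $l$ no linear estimate is possible.

**Theorem 2.** *There is an absolute constant $C$ such that, for $l\ge4$ and $k\ge2$,*
$$R(k,l)\le C\,(k\log k)^{\frac12+\frac3{l-3}}+l .$$
*The sets giving this bound can be chosen to have a smooth connected boundary with nondegenerate second fundamental form.*

So the dimension predicted by Arnold's conjecture can be almost the square of the true one.

**Corollary.** *An estimate $R(k,l)\ge c_lk^\gamma$ with $c_l>0$ holds for all $l$ and $k$ if and only if $\gamma\le1/2$. For fixed $l\ge4$, all limit points of $\log R(k,l)/\log k$ as $k\to\infty$ lie between $\frac12+\frac1l$ and $\frac12+\frac3{l-3}$. The function $R(k,l)$ has order exactly $k$ for $l\le2$, and is $o(k)$ for $l\ge10$.*

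We do not determine the exact exponent for any individual $l\ge3$, and we make no attempt to optimize $c_l$.

$L$-duality turns these theorems into statements about subspaces meeting all sections.

**Theorem 3.** *Let $k\ge2$. The sections of any $L$-convex-concave set are all met by one projective subspace of codimension $R(l+1,k-1)$, and no larger codimension can be guaranteed. For fixed $k$ this codimension is at least of order $n^{\min(1,\,1/2+1/(k-1))}$.*

### Methods and plan of the paper

In §1 we encode a convex-concave set by a function $h(v,\xi)$ which is convex in each variable. Such functions are the support functions of Ioffe's odd fans [Io]. Theorem 3 follows at once.

In §2 we find many orthonormal vectors over which the sections contain a ball of fixed radius. This is a two-variable version of the arguments of John [Jo] and Dvoretzky–Rogers [DR].

Theorem 1 is proved in §3. We look for a projection under which every section of the dual set contains the origin. First we factor out suitable centers of a net of sections. Then we keep a random set of coordinates, in the manner of [BT], and use the vectors of §2 to cancel the large coordinates of the remaining error. Milman's proof of Dvoretzky's theorem [Mi] supplies the last projection.

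In §4 we give an explicit convex-concave set, and in §5 we pass to a random section of it to prove Theorem 2. The random step uses Gluskin's method [Gl] with a decoupling of the kind used by Szarek and Tomczak-Jaegermann [ST]. Square-root thresholds for sections and projections of a single convex body appear in [ST], [GLT] and [MS].

## §1. Support functions and $L$-duality

### The function $h$

Write $\mathbb R^{n+1}=V\oplus W$, where $L=P(W)$, $\dim V=k$ and $\dim W=m=l+1$. We identify $V$ and $W$ with their duals by scalar products.

**Definition.** A *fan function* is a function $h:V\times W\to\mathbb R$ which is convex and positively homogeneous of degree one in each variable, and satisfies $h(-v,\xi)=h(v,-\xi)$.

A fan function is continuous. The functions $h(v,\cdot)$ and $h(\cdot,\xi)$ are the support functions of nonempty compact convex sets $F(v)\subset W$ and $K(\xi)\subset V$. Put
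$$A_h=\{[v:y]:\ v\ne0,\ y\in F(v)\}.$$

**Proposition 1.** *The $L$-convex-concave sets are exactly the sets $A_h$.*

*Proof.* Let $A$ be closed, disjoint from $L$, and have convex sections. Let $h(v,\cdot)$ be the support function of $F(v)=\{y:[v:y]\in A\}$, with $F(0)=\{0\}$. Since $F(tv)=tF(v)$ for real $t$, the function $h$ has all the required properties except possibly convexity in $v$. It is upper semicontinuous, because the cone over $A$ is closed and $|y|/|v|$ is bounded on it.

Projection from the hyperplane $P(\xi^\perp)\subset L$ is the map $[v:y]\mapsto[v:\langle y,\xi\rangle]$. The complement of the image of $A$ lifts to the union of the disjoint open cones $\pm\Gamma$, where
$$\Gamma=\{(v,t):t>h(v,\xi)\}.$$
If this complement is convex, its lift is also a union $\Gamma'\cup(-\Gamma')$ with $\Gamma'$ convex. Connectedness of $\Gamma'$ gives $\Gamma=\pm\Gamma'$, so $h(\cdot,\xi)$ is convex.

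Conversely, if $h$ is a fan function, then $A_h$ is closed, misses $L$ and has convex sections. The cone $\Gamma$ is open and convex and does not contain $0$. It therefore lies in an open half-space, and its projectivization is open and convex, q.e.d.

A subspace inside $A_h$ misses $L$. Hence it is the projectivized graph of a linear map $S:E\to W$, where $E\subset V$, such that
$$\langle Sv,\xi\rangle\le h(v,\xi)\qquad(v\in E,\ \xi\in W).\tag{1}$$
Let $\rho(h)$ be the largest possible dimension of $E$. Then $R(k,l)=\min_h\rho(h)$.

The number $\rho(h)$ is unchanged by invertible linear changes of $v$ and of $\xi$, by multiplication of $h$ by a positive number, and by subtraction of a bilinear form. Restriction to a subspace of $V$ cannot increase it. If $h_i\to h$ uniformly on the product of the unit spheres, then the corresponding maps in (1) are uniformly bounded. Compactness then gives
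$$\rho(h_i)\le\rho(h)\quad\text{for all large }i.\tag{2}$$

### Duality

Interchanging the variables gives a fan function $h^t$ on $W\times V$. Up to a sign in the coordinates, it describes the $L$-dual set of [KN1], whose sections are the sets $K(\xi)$.

*Proof of Theorem 3.* Suppose that a linear subspace $M\subset V\oplus W$ of codimension $r$ meets all the sections. Then $M$ projects onto $V$. So it is given by equations
$$\langle y,\xi\rangle=\langle S\xi,v\rangle,\qquad \xi\in E,$$
where $E\subset W$ has dimension $r$ and $S:E\to V$ is linear. By the Hahn–Banach theorem, such equations have a solution $y\in F(v)$ if and only if $\langle S\xi,v\rangle\le h(v,\xi)$ for all $\xi\in E$.

Thus the largest codimension of a subspace meeting all sections is $\rho(h^t)$. Its minimum over $h$ is $R(l+1,k-1)$. The last assertion follows from Theorem 1, q.e.d.

### Standard estimates

We write $|\cdot|$ for the Euclidean norm and for cardinality, and $B_1,B_2$ for the unit balls of $\ell_1,\ell_2$. We use the following facts; see [LT], [Pi].

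* A subset of the unit ball of an $r$-dimensional normed space contains an $\varepsilon$-net with at most $(1+2/\varepsilon)^r$ points. For $\varepsilon\le1$, the sphere $S^l$ has one with at most $C_l\varepsilon^{-l}$ points.
* If $\gamma$ is a standard Gaussian vector and $\varphi$ is $\Delta$-Lipschitz, then $\mathbf P(|\varphi(\gamma)-\mathbf E\varphi(\gamma)|>t)\le2e^{-t^2/2\Delta^2}$.
* (Symmetrization and the Khintchine–Kahane inequality.) For independent random vectors $Y_j$ in a Euclidean space and $q\ge2$,
$$\mathbf E\Big|\sum(Y_j-\mathbf EY_j)\Big|^q\le C_q\,\mathbf E\Big(\sum|Y_j|^2\Big)^{q/2}.$$
* (Urysohn's inequality.) For a convex body $\Omega\subset\mathbb R^d$, the number $(\operatorname{vol}\Omega/\operatorname{vol}B_2)^{1/d}$ is at most the mean of the support function of $\Omega$ over the unit sphere. For the convex hull of $N\ge2$ points of $B_2$ this mean is at most $C\sqrt{(\log N)/d}$.

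## §2. A normal form

In §§2–3 the constants $c,C,C_1,\dots$ are positive and depend only on $l$. Put
$$w(v,\xi)=h(v,\xi)+h(-v,\xi).$$
By (2), in proving Theorem 1 we may replace $h$ by $h+\varepsilon|v||\xi|$. So we assume that $w(v,\xi)>0$ for $v,\xi\ne0$.

### Contact points

**Lemma 1.** *After linear changes of the variables and a rescaling, $w(v,\xi)\le|v||\xi|$, and there is a symmetric, finitely supported random unit vector $\mathbf v\in V$ with*
$$\mathbf E\langle x,\mathbf v\rangle^2=\frac{|x|^2}k,\qquad \mathbf E\,w(\mathbf v,\zeta)^2\ge\frac{|\zeta|^2}m\qquad(x\in V,\ \zeta\in W).$$

*Proof.* Consider $\max_{|v|=|\xi|=1}w(Pv,Q\xi)$ as a function on $SL(V)\times SL(W)$. It is bounded below by a positive multiple of $\|P\|\|Q\|$, so it attains its minimum. We may assume that the minimum equals $1$ and is attained at the identity. Call unit vectors $(v,\xi)$ a *contact pair* if $w(v,\xi)=1$.

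We claim that $(\mathrm{Id}/k,\mathrm{Id}/m)$ is a convex combination of the points $(v\otimes v,\xi\otimes\xi)$ given by contact pairs. Otherwise separation gives traceless symmetric operators $X,Y$ with $\langle Xv,v\rangle+\langle Y\xi,\xi\rangle>0$ on all contact pairs. For unit vectors,
$$|e^{tX}v|\,|e^{tY}\xi|=1+t(\langle Xv,v\rangle+\langle Y\xi,\xi\rangle)+O(t^2).$$
By compactness, for small $t>0$ this exceeds $w(v,\xi)$ on all pairs of unit vectors. Then $(e^{-tX},e^{-tY})$ gives a maximum smaller than $1$, a contradiction.

View the convex combination as a random contact pair, and multiply its first component by an independent random sign. For a contact pair, the norm $w(v,\cdot)$ is at most $|\cdot|$, with equality at $\xi$. Its subgradient at $\xi$ is therefore $\xi$, so $w(v,\zeta)\ge|\langle\xi,\zeta\rangle|$. Squaring and averaging finishes the proof, q.e.d.

### Sections containing a ball

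**Proposition 2.** *There are $\theta>0$ and $\Lambda\ge1$, depending only on $l$, with the following property. If $k\ge C$, there is a fan function $h'$ on $\mathbb R^N\times\mathbb R^m$, $N=\lfloor\theta k\rfloor$, such that $\rho(h')\le\rho(h)$ and*
$$h'(v,\xi)\le\Lambda|v||\xi|,\qquad h'(\pm e_j,\xi)\ge|\xi|\quad(1\le j\le N).\tag{3}$$

*Proof.* Apply Lemma 1. Subtract a bilinear form so that $0\in K(\xi)$ for each vector $\xi$ of an orthonormal basis of $W$. This does not change $w$. For these basis vectors $0\le h(v,\pm\xi)\le w(v,\xi)\le|v|$. Hence $h(v,\xi)\le\sqrt m\,|v||\xi|$ for all $v,\xi$.

Put $a=1/(2\sqrt{2m})$, and let $\zeta$ be a unit vector. Since $w(\mathbf v,\zeta)\le1$, Lemma 1 gives $\mathbf P(w(\mathbf v,\zeta)\ge2a)\ge1/(2m)$. By symmetry,
$$\mathbf P\big(h(\mathbf v,\zeta)\ge a\big)\ge\frac1{4m}.$$

Let $u=v_1+\dots+v_q$ be a sum of independent copies of $\mathbf v$. Take a net $\mathcal N$ of the unit sphere of $W$ with mesh $a/(4q\sqrt m)$ and at most $Cq^l$ points. Fix $q=q(l)$ so large that $|\mathcal N|(1-\frac1{4m})^q\le\frac14$. Then, with probability at least $3/4$, every $\zeta\in\mathcal N$ has an index $s$ with $h(v_s,\zeta)\ge a$.

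For each $s$ and $\zeta\in\mathcal N$ choose $f\in K(\zeta)$, depending only on $v_s$ and $\zeta$, with $\langle f,v_s\rangle=h(v_s,\zeta)$. Independence gives $\mathbf E\langle f,u-v_s\rangle^2\le qm/k$. For large $k$, with probability at least $3/4$, all these scalar products are at most $a/2$ in absolute value.

When both events occur, $h(u,\cdot)\ge a/2$ on $\mathcal N$. Since $|u|\le q$, we get $h(u,\cdot)\ge a/4$ on the whole unit sphere.

Let $U\subset V$ be any subspace of dimension at most $\theta k$, and let $u_U$ be the orthogonal projection of $u$ to $U$. Then $\mathbf E|u_U|^2\le q\theta$. For small $\theta=\theta(l)$ we have $|u_U|\le a/(8\sqrt m)$ with probability at least $3/4$. So for some outcome $h(u-u_U,\zeta)\ge a|\zeta|/8$ for all $\zeta$. Normalizing $u-u_U$, we obtain a unit vector $e\perp U$ with
$$h(\pm e,\zeta)\ge\frac a{8q}|\zeta|\qquad(\zeta\in W).$$

Repeating this gives orthonormal vectors $e_1,\dots,e_N$. Restrict $h$ to their span and multiply it by $8q/a$, q.e.d.

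## §3. Existence of a large subspace

### Two lemmas on random projections

For $y\in\mathbb R^N$, let $y_J$ denote its restriction to the coordinates in $J$.

**Lemma 2.** *Let $N\ge3$, and let $p=1$ or $0<p\le N^{-1/6}$. Include each index in $J\subset\{1,\dots,N\}$ independently with probability $p$. For every $b>0$ there is $C(b)\ge1$ such that, for each $y\in\mathbb R^N$, with probability at least $1-N^{-b}$,*
$$y_J\in C(b)\,|y|\,(B_1+\sqrt p\,B_2).$$

*Proof.* The case $p=1$ is trivial. Otherwise assume $|y|=1$, and let $s$ be a positive integer. If $X$ is a sum of independent $[0,1]$-valued variables and $\mathbf EX\le\log N$, then $\mathbf Ee^X\le e^{(e-1)\mathbf EX}\le N^2$. Hence
$$\mathbf P(X\ge s\log N)\le N^{2-s}.\tag{4}$$
Divide the coordinates into three groups.

At most $p^{-1/2}$ coordinates satisfy $|y_i|>p^{1/4}$. The probability that $s$ of them lie in $J$ is at most $p^{s/2}\le N^{-s/12}$. Otherwise they contribute at most $s$ to the $\ell_1$-norm.

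At most $(\log N)/p$ coordinates satisfy $\sqrt{p/\log N}<|y_i|\le p^{1/4}$. By (4), except with probability $N^{2-s}$, at most $s\log N$ of them lie in $J$. They then contribute at most $sN^{-1/24}\log N\le9s$ to the $\ell_1$-norm.

For the remaining coordinates apply (4) to $X=p^{-1}\log N\sum y_i^2$, summed over those which lie in $J$. Except with probability $N^{2-s}$, this part of $y_J$ has Euclidean norm at most $\sqrt{sp}$.

It remains to take $s$ large in terms of $b$, q.e.d.

The next lemma is Milman's argument [Mi].

**Lemma 3.** *Let $T\subset\Delta B_2\subset\mathbb R^I$ be compact. Put $\varphi(y)=\max_{t\in T}\langle y,t\rangle$, and suppose that $\omega=\mathbf E\varphi(\gamma)>0$. Let $G:\mathbb R^r\to\mathbb R^I$ be a standard Gaussian matrix. With probability at least $1-2\cdot21^re^{-\omega^2/8\Delta^2}$, we have $\varphi(Gz)\ge\omega/3$ for all unit vectors $z$.*

*Proof.* With this probability, $\omega/2\le\varphi(Gz)\le3\omega/2$ on a $\frac1{10}$-net of the sphere. By sublinearity, the maximum $M$ of $\varphi(Gz)$ on the sphere satisfies $M\le3\omega/2+M/10$. So $M\le5\omega/3$, and the minimum is at least $\omega/2-M/10\ge\omega/3$, q.e.d.

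### Proof of Theorem 1

Since $R(k,l)\ge1$, we may assume that $k$ is large in terms of $l$. By Proposition 2 it suffices to treat a fan function $h$ on $\mathbb R^N\times\mathbb R^m$ satisfying (3). Then $K(\xi)\subset\Lambda|\xi|B_2$, and the Hausdorff distance between $K(\xi)$ and $K(\zeta)$ is at most $\Lambda|\xi-\zeta|$. Put
$$d=N^{\min(1,\frac12+\frac1l)},\qquad p=d/N,\qquad\delta=N^{-1/l}.$$
The number $p$ satisfies the assumption of Lemma 2. Also $\delta d\le\sqrt N$, that is,
$$\delta d\sqrt p\le\sqrt d.\tag{5}$$
We must show that $\rho(h)\ge cd$.

**Step 1: points in the sections.** Let $\mathcal N_t$ be a $2^{-t}$-net of $S^l$ with at most $C_02^{tl}$ points. We treat these nets as disjoint levels of a tree. Each $\zeta\in\mathcal N_t$ has a parent $\zeta'\in\mathcal N_{t-1}$ with $|\zeta-\zeta'|\le2^{1-t}$.

Let $C_1$ be the constant of Lemma 2 for $b=2l+2$. We use three levels:

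* $t_0$ is a constant with $2\Lambda C_12^{-t_0}\le1/4$;
* $t_1$ is the largest integer with $C_02^{t_1l}\le N/(160\Lambda^2)$, so $2^{-t_1}\le C\delta$;
* $t_2=\lceil2\log_2N\rceil$.

For large $N$ we have $t_0<t_1<t_2$. Write $\mathcal N=\mathcal N_{t_2}$, so that $|\mathcal N|\le CN^{2l}$.

For $\zeta\in\mathcal N_{t_0}$, use (3) to choose $f_j^\pm(\zeta)\in K(\zeta)$ with $\pm\langle f_j^\pm(\zeta),e_j\rangle\ge1$. For $\zeta\in\mathcal N_t$ with $t>t_0$, let $f_j^\pm(\zeta)$ be the point of $K(\zeta)$ nearest to $f_j^\pm(\zeta')$. These two points are at distance at most $2\Lambda2^{-t}$. Thus, if $\zeta_t$ is the ancestor of $\zeta\in\mathcal N$ at level $t\ge t_0$,
$$|f_j^\pm(\zeta)-f_j^\pm(\zeta_t)|\le2\Lambda2^{-t}.\tag{6}$$

Put
$$g_j=\tfrac12(f_j^++f_j^-),\qquad\bar g=\frac1N\sum_jg_j .$$
Let $\Pi$ be the orthogonal projection whose kernel is spanned by the vectors $\bar g(\zeta)$, $\zeta\in\mathcal N_{t_1}$. By (6),
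$$|\Pi\bar g(\zeta)|\le C\delta\qquad(\zeta\in\mathcal N).\tag{7}$$
Call an index $j$ *regular* if $|e_j-\Pi e_j|\le1/(4\Lambda)$. Since $\sum_j|e_j-\Pi e_j|^2=\dim\ker\Pi\le N/(160\Lambda^2)$, at least $9N/10$ indices are regular.

**Step 2: choice of coordinates.** Take $J$ as in Lemma 2, and put
$$X_j=\sum_{\zeta\in\mathcal N_{t_0},\ \pm}\ \sum_{i\in J\setminus\{j\}}\langle\Pi f_j^\pm(\zeta),e_i\rangle^2,\qquad Y(\zeta)=\sum_{j\in J}g_j(\zeta)-d\,\bar g(\zeta).$$
We claim that some $J$ has all the following properties.

(a) $|J|\le2d$, and $J$ contains at least $3d/4$ regular indices.

(b) The inclusion of Lemma 2 holds, with constant $C_1$, for all the vectors $\Pi\bar g(\zeta)$ and $\Pi\big(f_j^\pm(\zeta)-f_j^\pm(\zeta_{t_0})\big)$, $\zeta\in\mathcal N$.

(c) $\sum_{j\in J}X_j\le C_2dp$.

(d) $|Y(\zeta)|\le C\sqrt d$ for all $\zeta\in\mathcal N$.

The probability of (a) tends to $1$ by Chebyshev's inequality. So does the probability of (b), since it concerns $O(N^{2l+1})$ vectors chosen independently of $J$. The sum in (c) has expectation at most $2|\mathcal N_{t_0}|\Lambda^2Np^2=Cdp$. Hence (c) has probability at least $0.9$ for a suitable $C_2$.

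For (d), let $y_j$ be vectors of length at most $1$. The Khintchine–Kahane estimate of §1 gives
$$\mathbf E\Big|\sum_{j\in J}y_j-p\sum_jy_j\Big|^{2l}\le C\,\mathbf E|J|^l\le Cd^{\,l}.$$
Apply this, after scaling, to the vectors $g_j(\zeta)-g_j(\zeta')$. For $t>t_0$ we get
$$\mathbf E\max_{\zeta\in\mathcal N_t}|Y(\zeta)-Y(\zeta')|\le C|\mathcal N_t|^{1/2l}\,2^{-t}\sqrt d\le C2^{-t/2}\sqrt d .$$
In the same way $\mathbf E\max_{\mathcal N_{t_0}}|Y|\le C\sqrt d$. Summing over $t$ and using Markov's inequality shows that (d) has probability at least $0.9$ for a suitable $C$. This proves the claim.

Fix such a $J$. Let $I$ be the set of regular $j\in J$ with $X_j\le4C_2p$. By (a) and (c), $d/2\le|I|\le2d$. Define a contraction $P:\mathbb R^N\to\mathbb R^I$ by $Px=(\Pi x)_I$.

**Step 3: cancelling the large coordinates.** Fix $\zeta\in\mathcal N$ and omit it from the notation. For $j\in I$, regularity and (6) give
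$$\pm\langle Pf_j^\pm,e_j\rangle\ge1-\tfrac14-\tfrac14=\tfrac12.\tag{8}$$
The other coordinates of $Pf_j^\pm$ form a vector in $\frac14B_1+C_3\sqrt p\,B_2$. Indeed, the contribution of $f_j^\pm(\zeta_{t_0})$ has length at most $\sqrt{X_j}$. The remaining contribution lies in $\frac14(B_1+\sqrt pB_2)$, by (b) and (6).

Let $z\in\mathbb R^I$ satisfy $\max_i|z_i|=|z_j|=1$. Choosing the sign of $z_j$, we obtain
$$\langle Pf_j^\pm,z\rangle\ge\tfrac14-C_3\sqrt p\,|z|.$$
Comparison of support functions now yields
$$\tfrac14B_1\subset PK(\zeta)+C_3\sqrt p\,B_2.\tag{9}$$

By (7) and (b), we can write $dP\bar g=y'+y''$ with $\|y'\|_1\le C\delta d$ and $|y''|\le C\delta d\sqrt p$. Put $\lambda=4\|y'\|_1$. By (9) there is $x\in K(\zeta)$ with $|y'+\lambda Px|\le C_3\lambda\sqrt p$. Consider the point
$$o=P\Big(\sum_{j\in J}g_j+\lambda x\Big)=PY+y''+(y'+\lambda Px).$$
By (d) and (5), $|o|\le C\sqrt d$.

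**Step 4: a wide set near the origin.** Let $Z$ be the $I\times I$ matrix with columns $\frac12P(f_j^+-f_j^-)$. Its columns have length at most $\Lambda$. By (8), its diagonal entries are at least $1/2$. Put
$$T_\zeta=\big\{o+Z\sigma:\ \sigma\in[-1,1]^I,\ |Z\sigma|\le10\Lambda^2\sqrt{|I|}\big\}.$$
Each point $g_j+\frac12\sigma_j(f_j^+-f_j^-)$ belongs to the convex set $K(\zeta)$. Therefore
$$T_\zeta\subset C\sqrt d\,B_2,\qquad T_\zeta\subset\kappa_\zeta\,PK(\zeta),\quad\text{where }\ \kappa_\zeta=|J|+\lambda\le Cd.\tag{10}$$

Let $\gamma$ be a standard Gaussian vector in $\mathbb R^I$, and let $\sigma$ be its vector of signs. Then
$$\mathbf E\langle\gamma,Z\sigma\rangle=\sqrt{2/\pi}\,\operatorname{tr}Z\ge|I|/\sqrt{2\pi}.$$
On the event $|Z\sigma|>10\Lambda^2\sqrt{|I|}$, replace $\sigma$ by $0$. Since $|\gamma|$ and $\sigma$ are independent, this changes the expectation by at most
$$\frac{\mathbf E|\gamma|\cdot\mathbf E|Z\sigma|^2}{10\Lambda^2\sqrt{|I|}}\le\frac{|I|}{10}.$$
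As $\mathbf E\langle\gamma,o\rangle=0$, we conclude that
$$\mathbf E\max_{t\in T_\zeta}\langle\gamma,t\rangle\ge|I|/4\ge d/8.\tag{11}$$

**Step 5: the subspace.** Take $r=\lfloor cd\rfloor$ with $c$ small. By (10) and (11), the conclusion of Lemma 3 fails for a given $T_\zeta$ with probability at most $2e^{-c'd}$. There are at most $CN^{2l}$ such sets, and $d\ge\sqrt N$. Also $\mathbf E\|G\|^2\le r|I|\le N^2$. So some matrix $G$ with $\|G\|\le3N$ satisfies the conclusion for all $\zeta\in\mathcal N$.

For a unit vector $z\in\mathbb R^r$ and $\zeta\in\mathcal N$, (10) gives
$$h(P^*Gz,\zeta)=\max_{x\in K(\zeta)}\langle Gz,Px\rangle\ge\frac d{24\kappa_\zeta}\ge c''.$$
Every unit vector $\xi$ is within $N^{-2}$ of $\mathcal N$. Hence
$$h(P^*Gz,\xi)\ge c''-3\Lambda/N>0.$$
In particular $P^*G$ is injective, and (1) holds on its image with $S=0$. Thus $\rho(h)\ge r$, q.e.d.

## §4. An explicit convex-concave set

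In §§4–5 all constants are absolute, and we number them afresh. We say that $u\in\mathbb R^N$ has a *$\tau$-peak* if $|u_j|>\tau\max_{i\ne j}|u_i|$ for some $j$.

**Proposition 3.** *There is $C_0\ge1$ with the following property. Let $0<\delta\le1/12$, $2\le N\le(12\delta)^{-l}$ and $\tau=9C_0\delta^{-3}$. Then there is a fan function $H$ on $\mathbb R^N\times\mathbb R^{l+1}$ such that $H(u,\cdot)$ takes a negative value whenever $u$ has a $\tau$-peak.*

*Proof.* A maximal $6\delta$-separated subset of the ball of radius $1/2$ in $\mathbb R^l$ has at least $(12\delta)^{-l}$ points. Lifting $N$ of them to the upper hemisphere gives unit vectors $\xi_1,\dots,\xi_N$ with $|\xi_i\pm\xi_j|\ge6\delta$ for $i\ne j$.

Let $s_j(\xi)$ be the distance from $\xi$ to the line $\mathbb R\xi_j$. A unit vector with $s_j\le2\delta$ is at distance less than $3\delta$ from $\xi_j$ or $-\xi_j$. So the closed cones $\{s_j(\xi)\le2\delta|\xi|\}$ meet only at the origin.

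Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\psi_j(\xi)=\langle\xi,\xi_j\rangle\,\chi\Big(\frac{s_j(\xi)}{\delta|\xi|}\Big),\qquad\psi_j(0)=0.$$
This function is odd and homogeneous of degree one. It is locally linear outside the shell
$$\Sigma_j=\{\delta|\xi|\le s_j(\xi)\le2\delta|\xi|\}.$$
At a unit vector $\xi$ its Hessian annihilates $\xi$ and has norm at most $C_0\delta^{-2}$, with an absolute constant $C_0\ge1$. The Hessian of $|\xi|$ there is the orthogonal projection onto $\xi^\perp$. Hence
$$\text{the functions }\ C_0\delta^{-2}|\xi|\pm\psi_j(\xi)\ \text{ are convex.}\tag{12}$$

Put $\eta=\delta^3/(3C_0)=3/\tau$, and define
$$b_j(t,\xi)=|t|\big(|\xi|+s_j(\xi)\big)-t\langle\xi,\xi_j\rangle,$$
$$H(u,\xi)=\max_jb_j(u_j,\xi)-\eta\sum_ju_j\psi_j(\xi).$$
Note that
$$|t|\,s_j(\xi)\le b_j(t,\xi)\le3|t||\xi|.\tag{13}$$
The function $H$ is continuous, positively homogeneous in each variable and convex in $u$. It satisfies $H(-u,\xi)=H(u,-\xi)$.

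To prove convexity in $\xi$, it suffices to prove it near each unit vector $\xi^0$. This gives convexity along lines missing the origin, and then along all lines by continuity. If $\xi^0$ lies in no shell, the sum is linear near $\xi^0$ and there is nothing to prove.

Suppose that $\xi^0\in\Sigma_j$. Near $\xi^0$ the sum reduces to $u_j\psi_j$. Moreover, the maximum may be taken over only those indices $i$ at which it is attained at $\xi^0$. For such $i$, (13) gives $3|u_i|\ge\delta|u_j|$, that is,
$$|u_i|\ge C_0\delta^{-2}\eta|u_j|.$$
By (12), $|u_i||\xi|-\eta u_j\psi_j(\xi)$ is convex. Hence so is $b_i(u_i,\xi)-\eta u_j\psi_j(\xi)$. Thus $H(u,\cdot)$ is a maximum of convex functions near $\xi^0$, and $H$ is a fan function.

Finally, let $u$ have a $\tau$-peak at $j$, and take $\xi=\operatorname{sign}(u_j)\,\xi_j$. Then $b_j(u_j,\xi)=0$, so
$$H(u,\xi)\le3\max_{i\ne j}|u_i|-\eta|u_j|<0,$$
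q.e.d.

## §5. Sets without large subspaces

### Peaks in every subspace

**Proposition 4.** *Let $k$ be sufficiently large and $1\le\tau\le\sqrt k$. Put $s=\lceil2k\log(18k)\rceil$ and $N=\lceil8\tau s\rceil$. There is a linear map $\Phi:\mathbb R^k\to\mathbb R^N$ such that every subspace of dimension at least $C_1\tau\sqrt{k\log k}$ contains a vector $v$ for which $\Phi v$ has a $\tau$-peak.*

*Proof.* Put $d=\lceil C_1\tau\sqrt{k\log k}\rceil$. We may assume $d\le k$. For large $k$ we have $\log N\le2\log k\le d$.

Let $x_1,\dots,x_N$ be independent standard Gaussian vectors in $\mathbb R^k$, and put $(\Phi v)_i=\langle x_i,v\rangle$. Except with probability $2Ne^{-k/2}$, all of them have length at most $2\sqrt k$. Assume this, and suppose that a $d$-dimensional subspace $E$ gives no peak.

By the Hahn–Banach theorem there are numbers $c_{ji}$, with $c_{jj}=0$ and $\sum_i|c_{ji}|\le\tau$, such that
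$$\langle x_j,v\rangle=\sum_ic_{ji}\langle x_i,v\rangle\qquad(v\in E).$$
Select indices independently with probability $1/(4\tau)$. By Markov's inequality, with probability at least $1/(8\tau)$ a given $j$ is selected and the sum of $|c_{ji}|$ over the selected $i$ is at most $1/2$. So there is a set $J$ with $|J|=s$ and $\sum_{i\in J}|c_{ji}|\le1/2$ for all $j\in J$. Taking the maximum over $j\in J$ in the identity above, we obtain
$$\max_{j\in J}|\langle x_j,v\rangle|\le2\tau\max_{i\notin J}|\langle x_i,v\rangle|\qquad(v\in E).\tag{14}$$

Fix in advance a net in the set of isometric embeddings $\mathbb R^d\to\mathbb R^k$, with mesh $1/(6\tau\sqrt k)$ in operator norm and at most $(18k)^{kd}$ elements. Let $Q$ be an element of this net approximating an isometry onto $E$. By (14), for $j\in J$ and $z\in\mathbb R^d$,
$$|\langle Q^*x_j,z\rangle|\le2\tau\max_{i\notin J}|\langle Q^*x_i,z\rangle|+|z|.$$
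Equivalently,
$$Q^*x_j\in\Omega:=2\tau\operatorname{conv}\{\pm Q^*x_i:i\notin J\}+B_2\qquad(j\in J).\tag{15}$$

Now fix $J$ and $Q$, and condition on the vectors $x_i$, $i\notin J$, all of length at most $2\sqrt k$. Urysohn's inequality and the bound $(\operatorname{vol}B_2)^{1/d}\le C/\sqrt d$ give
$$(\operatorname{vol}\Omega)^{1/d}\le\frac C{\sqrt d}\Big(1+\tau\sqrt{\frac{k\log k}d}\Big)\le e^{-2},$$
provided $C_1$ is large. The vectors $Q^*x_j$, $j\in J$, are independent standard Gaussian vectors in $\mathbb R^d$, and their density is at most $1$. So (15) has conditional probability at most $e^{-2ds}$.

Summing over $J$ and $Q$, the probability that $\Phi$ fails is at most
$$2Ne^{-k/2}+N^s(18k)^{kd}e^{-2ds}\le2Ne^{-k/2}+e^{-ds/2}<1,$$
q.e.d.

### Proof of Theorem 2

Let $s$ be as in Proposition 4, and put
$$C_2=9\cdot12^3C_0,\qquad X=(9C_2s)^{1/(l-3)},\qquad\delta=\frac1{12X},\qquad\tau=9C_0\delta^{-3}=C_2X^3.$$
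Since $l\ge4$, we have $\tau\le C(k\log k)^{3/(l-3)}$. If $k$ is bounded or $\tau>\sqrt k$, the required estimate holds for every $h$, because $\rho(h)\le k$.

Otherwise let $N=\lceil8\tau s\rceil$. Then $N\le9\tau s=X^l=(12\delta)^{-l}$, so Propositions 3 and 4 both apply. Define a fan function on $\mathbb R^k\times\mathbb R^{l+1}$ by
$$h(v,\xi)=H(\Phi v,\xi).$$
Suppose that $S:E\to W$ satisfies (1). For $v\in\ker S$ we have $h(v,\cdot)\ge0$, so $\Phi v$ has no $\tau$-peak. Hence
$$\dim E\le\dim\ker S+l+1\le C_1\tau\sqrt{k\log k}+l+1\le C(k\log k)^{\frac12+\frac3{l-3}}+l .$$

It remains to smooth the set. Average $h(Uv,U'\xi)$ over $(U,U')\in SO(V)\times SO(W)$ with a smooth probability density concentrated near the identity, and add $\varepsilon|v||\xi|$. The result is a fan function arbitrarily close to $h$. By (2) we may assume that $\rho$ has not increased. Denote the new function again by $h$. It is smooth for $v,\xi\ne0$, and its partial Hessians $h_{vv}$ and $h_{\xi\xi}$ are positive definite on $v^\perp$ and $\xi^\perp$ respectively.

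The boundary of the cone over $A_h$ is the image of the smooth embedding
$$(v,\xi)\mapsto\big(v,\nabla_\xi h(v,\xi)\big),\qquad v\ne0,\ |\xi|=1.$$
In particular, $\partial A_h$ is smooth and connected. By Euler's identity, $(-\nabla_vh,\xi)$ is a normal vector. Pair its differential with the differential of the embedding. The mixed derivatives cancel, and the second fundamental form is proportional to
$$h_{\xi\xi}(\dot\xi,\dot\xi)-h_{vv}(\dot v,\dot v).$$
Its kernel is the generator of the cone. So on $\partial A_h$ it is nondegenerate, with $l$ squares of one sign and $k-1$ of the other, q.e.d.

The Corollary follows by comparing the exponents in Theorems 1 and 2: the number $3/(l-3)$ tends to $0$, and it is less than $1/2$ for $l\ge10$.
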